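\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\type}{type}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Db}{\mathsf{D}^{\mathrm b}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
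\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innercustomtheorem}{Theorem}
\newenvironment{customtheorem}[1]
{\renewcommand\theinnercustomtheorem{#1}\innercustomtheorem}
{\endinnercustomtheorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{para}[theorem]{}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Sharp test properties of Cohen-Macaulay modules]{Sharp test properties of Cohen-Macaulay modules of small multiplicity and unboundedness of Bass numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13D07, 13C14, 13D02, 13H10, 13H15}
\keywords{Vanishing of Ext and Tor; Test modules; Cohen-Macaulay modules; Multiplicity; Bass numbers; Gorenstein rings}

\begin{document}

\begin{abstract}
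Dey, Ghosh and Saha proved that a CM (Cohen-Macaulay) module $M$ with $e(M)<2\mu(M)$ detects finite homological dimension through a number of vanishing Ext or Tor modules that is linear in Betti or Bass numbers. We lower this number to a logarithm, remove the CM hypothesis on the ring or the tested module, and reach $e(M)=2\mu(M)$ unless $M$ has minimal multiplicity. For projective dimension, we construct examples in which our number cannot be lowered by one. In the remaining boundary case, we show that $\Ext_R^{\gg0}(M,R)=0$ forces $R$ to be Gorenstein, as those authors asked. This is deduced from a theorem of independent interest: the Bass numbers of every non-Gorenstein Noetherian local ring tend to infinity. In particular, Huneke's question on bounded Bass numbers has an affirmative answer.
\end{abstract}

\maketitle

\section{Introduction}

In this article, $(R,\fm,k)$ is a commutative Noetherian local ring, and modules are finitely generated unless otherwise stated.

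A test module is one against which the vanishing of Ext or Tor forces finite projective or injective dimension. Extending results of Huneke-\c{S}ega-Vraciu \cite{HSV04} over Artinian rings, Dey-Ghosh-Saha \cite[Thms.~A and B]{DGS} showed that a CM (Cohen-Macaulay) module $M$ with $e(M)<2\mu(M)$ is a test module, and that finitely many vanishings suffice. To test $\pd_R(N)$, they use $\dim(M)+\beta_j^R(N)$ consecutive Tor modules. To test $\id_R(N)$, they assume that $R$ or $N$ is CM, or that $M$ has minimal multiplicity. Our aim is to find out how many vanishings are really needed, and what happens when $e(M)=2\mu(M)$. The undefined symbols below are explained in Section~\ref{sec:prelim}.

\begin{notation}\label{notation}
For a nonzero CM module $M$, set
\[
\gamma(M):=\begin{cases}
\dfrac{e(M)}{\mu(M)}-1 & \text{if $M$ has minimal multiplicity},\\[2ex]
\dfrac{e(M)-1}{\mu(M)}-1 & \text{otherwise},
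\end{cases}
\qquad \gamma'(M):=\frac{e(M)}{\type(M)}-1.
\]
For $0\le\gamma<1$ and an integer $b\ge0$, let $\ell(\gamma,b)$ be the least integer $\ell\ge1$ such that $\ell\ge b$ or $\gamma^{\ell}b<1$. Thus, when $\gamma>0$ and $b\ge1$,
\[
\ell(\gamma,b)=\min\big\{b,\ 1+\lfloor\log_{1/\gamma}b\rfloor\big\}.
\]
\end{notation}

\begin{customtheorem}{A}[See Theorem~\ref{thm:test}]\label{thm-A}
Let $M$ and $N$ be nonzero $R$-modules, where $M$ is CM of dimension $r$.
\begin{enumerate}[\rm(1)]
\item Assume that $e(M)<2\mu(M)$, or that $e(M)=2\mu(M)$ and $M$ does not have minimal multiplicity.
\begin{enumerate}[\rm(a)]
\item If, for some $j\ge0$, one has $\Tor_n^R(M,N)=0$ whenever $j-r<n\le j+\ell(\gamma(M),\beta_j^R(N))$, then $\pd_R(N)<\infty$.
\item If, for some $j\ge\depth(N)$, one has $\Ext^n_R(M,N)=0$ whenever $j-r<n\le j+\ell(\gamma(M),\mu^j_R(N))$, then $\id_R(N)<\infty$.
\end{enumerate}
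\item Assume that $e(M)<2\type(M)$. If, for some $j\ge0$, one has $\Ext^n_R(N,M)=0$ whenever $j<n\le j+r+\ell(\gamma'(M),\beta_j^R(N))$, then $\pd_R(N)<\infty$.
\end{enumerate}
\end{customtheorem}

This contains both Theorems~A and~B of \cite{DGS}; see Remark~\ref{rmk:compare}. Its proof refines the length counts of \cite[Lem.~1.4]{HSV04} and \cite[Lems.~5.1 and 6.1]{DGS1}. The harder point is that these counts give the correct answer. One might hope for a bound independent of $N$, as for Ulrich modules \cite{DG23}. Heitmann's counterexample to the rigidity conjecture \cite{Hei93} exhibits a single unexpected vanishing of Tor against a module of length three. We produce arbitrarily many.

\begin{customtheorem}{B}[See Theorem~\ref{thm:sharp}]\label{thm-B}
Let $k$ be a field and $a,b,s$ be positive integers. There exist a local $k$-algebra $R$ and $R$-modules $M$ and $N$ such that $\fm^2M=0$, $\mu(M)=a$, $e(M)=a+b$, $\pd_R(N)=\infty$, and
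\[
\Tor_n^R(M,N)=0\quad\text{for all }1\le n\le s.
\]
Moreover, either of the following can be arranged.
\begin{enumerate}[\rm(1)]
\item $\ell(\gamma(M),\beta_0^R(N))=s+1$, provided that $b=1$ and $a$ is large compared with $s$.
\item $\beta_0^R(N)\le\Gamma^s$, where $\Gamma$ depends only on $a$ and $b$.
\end{enumerate}
\end{customtheorem}

By (1), every value $\ell\ge2$ occurs in an example for Theorem~\ref{thm-A}.(1).(a) where $\ell-1$ vanishings are not enough. By (2), logarithmically many vanishings are needed even when $\mu(M)$ and $e(M)$ are fixed. Matlis duality gives the same conclusions for Theorem~\ref{thm-A}.(2).

The modules with $e(M)\le2\mu(M)$ that Theorem~\ref{thm-A} omits have minimal multiplicity and satisfy $e(M)=2\mu(M)$. They need not be test modules \cite[Example~3.10]{DGS}. It was asked in \cite[Ques.~5.2]{DGS} whether they still detect the Gorenstein property. This was confirmed there for quotients of Golod rings by regular sequences and for some classes of CM rings. We settle the question in general.

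\begin{customtheorem}{C}[See Theorem~\ref{thm:Gor}]\label{thm-C}
Let $M$ be a nonzero CM $R$-module with $e(M)\le2\mu(M)$. If $\Ext_R^{\gg0}(M,N)=0$ for some nonzero module $N$ of finite G-dimension, for instance $N=R$, then $R$ is Gorenstein.
\end{customtheorem}

The hypothesis of Theorem~\ref{thm-C} makes the Bass numbers of $R$ bounded. Huneke asked whether a CM local ring with bounded Bass numbers must be Gorenstein; see \cite{JL07} and \cite[Ques.~2.1]{NS20}. Exponential growth has been established for many classes of non-Gorenstein rings \cite{JL07,CSV10,LM20}, most recently by Kimura \cite{Kim26} for positively graded CM domains. Unboundedness is also known when $R$ has a nontrivial semidualizing module \cite{Sat08}. Our last theorem needs no hypothesis on the ring.

\begin{customtheorem}{D}[See Theorem~\ref{thm:Betti} and Corollary~\ref{cor:Bass}]\label{thm-D}
If $R$ is not Gorenstein, then $\lim_{n\to\infty}\mu_R^n(R)=\infty$. More generally, the Betti numbers of a semidualizing complex tend to infinity unless it is a shift of $R$, and its Bass numbers tend to infinity unless it is dualizing.
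\end{customtheorem}

Here is the idea when $R$ is a finite-dimensional algebra. If the Betti numbers of the canonical module are bounded, then its syzygies lie in finitely many varieties of modules. One of them therefore lies in the closure of the set of later ones. By semicontinuity, its Bass numbers are at least the generic ones. But a direct computation shows that the former are bounded, while the latter are not. We do not prove exponential growth of Bass numbers, which remains open in general.

The article is organized as follows. Section~\ref{sec:prelim} fixes terminology and recalls standard reductions. Theorems~\ref{thm-A}, \ref{thm-B} and \ref{thm-D} are proved in Sections~\ref{sec:test}, \ref{sec:sharp} and \ref{sec:Bass} respectively. Section~\ref{sec:Gor} contains Theorem~\ref{thm-C} and an application to the Generalized Auslander-Reiten Conjecture.

\section{Preliminaries}\label{sec:prelim}

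For an $R$-module $M$, we write $\lambda(M)$, $\mu(M)$ and $e(M)$ for its length, minimal number of generators and Hilbert-Samuel multiplicity. The derived category of complexes with bounded and finitely generated homology is $\Db(R)$. For $X\in\Db(R)$, the Betti and Bass numbers are $\beta_n^R(X):=\dim_k\Tor_n^R(k,X)$ and $\mu^n_R(X):=\dim_k\Ext^n_R(k,X)$. We set $\type(M):=\mu_R^{\depth(M)}(M)$ and $P^R_M(t):=\sum_n\beta^R_n(M)t^n$. Matlis duality is denoted by $(-)^\vee$, and the shift by $\Sigma$. A complex $F$ of finitely generated free modules is minimal if $\partial(F)\subseteq\fm F$.

\begin{definition}
A CM module $M$ of dimension $r$ has minimal multiplicity if $e(M)=\mu(\fm M)+(1-r)\mu(M)$.
\end{definition}

One always has $e(M)\ge\mu(M)$, and equality implies minimal multiplicity \cite[Rmk.~2.8]{DGS}. Hence $\gamma(M)\ge0$. The hypothesis of Theorem~\ref{thm-A}.(1) says exactly that $\gamma(M)<1$.

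\begin{para}\label{para:reduction}
Passing to the completion of $R[X]_{\fm[X]}$ preserves the invariants above and the vanishing of Ext and Tor; see \cite[Rmks.~2.6 and 2.7]{DGS}. So suppose that $R$ is complete and $k$ is infinite. Let $M\ne0$ be CM of dimension $r$. Then there is an $M$-regular sequence $\bx=x_1,\dots,x_r$ such that $L:=M/\bx M$ satisfies
\[
\lambda(L)=e(M),\qquad\mu(L)=\mu(M),\qquad\type(L)=\type(M).
\]
The long exact sequences give the following for all integers $j,t$; see \cite[Lem.~2.3]{DG23}.
\begin{enumerate}[\rm(1)]
\item If $\Tor^R_n(M,N)=0$ for $j-r<n\le j+t$, then $\Tor^R_n(L,N)=0$ for $j<n\le j+t$.
\item If $\Ext_R^n(M,N)=0$ for $j-r<n\le j+t$, then $\Ext_R^n(L,N)=0$ for $j<n\le j+t$.
\item If $\Ext_R^n(N,M)=0$ for $j<n\le j+t+r$, then $\Ext_R^n(N,L)=0$ for $j<n\le j+t$.
\end{enumerate}
\end{para}

\begin{para}\label{para:Roberts}
If $\id_R(N)=\infty$, then $\mu_R^n(N)\ne0$ for all $n\ge\depth(N)$; see \cite[II, Thm.~2]{Rob76}.
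\end{para}

\begin{definition}\cite{Chr01}
A complex $C\in\Db(R)$ is semidualizing if $\RHom_R(C,C)\simeq R$ via the homothety map. It is dualizing if, in addition, $\id_R(C)<\infty$. A module $N$ has finite $\mathrm G_C$-dimension if $N^\dagger:=\RHom_R(N,C)$ lies in $\Db(R)$ and the natural map $N\to\RHom_R(N^\dagger,C)$ is an isomorphism. For $C=R$, this is finite G-dimension. The module $N=C$ qualifies whenever $C$ is a module.
\end{definition}

\section{Vanishing of Ext and Tor for CM modules of small multiplicity}\label{sec:test}

All the test properties come from one lemma on minimal complexes. The bound for the number of generators of a submodule used in its proof goes back to Watanabe \cite{Wat87}.

\begin{lemma}\label{lem:ratio}
Let $M$ and $L$ be as in {\rm\ref{para:reduction}}, and let $F$ be a minimal complex with $b_n:=\rank F_n$. If $\HH_n(F\otimes_RL)=0$, then $b_n\le\gamma(M)b_{n-1}$. Equality holds if, in addition, $M$ has minimal multiplicity and $\HH_{n-1}(F\otimes_RL)=0$.
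\end{lemma}

\begin{proof}
Set $a:=\mu(M)$, $e:=e(M)$ and $L':=\fm M/\bx\fm M$. As $\bx$ is $M$-regular, $\bx M/\bx\fm M\cong(M/\fm M)^r$. Hence $\lambda(L')=e+(r-1)a$. Since $\mu(L')=\mu(\fm M)$, the module $M$ has minimal multiplicity if and only if $\fm L'=0$.

Write $G:=F\otimes_RM$, and consider the map
\[
\Psi\colon G_n\oplus G_{n-1}^{\,r}\longrightarrow\fm G_{n-1}/\bx\fm G_{n-1}\cong(L')^{b_{n-1}},\qquad(u,v_1,\dots,v_r)\mapsto\partial u+\textstyle\sum_ix_iv_i.
\]
Let $(u,v_1,\dots,v_r)\in\Ker\Psi$. Then $u$ is a cycle modulo $\bx$, so $u\in\partial G_{n+1}+\bx G_n\subseteq\fm G_n$. It follows that $\partial u\in\bx\fm G_{n-1}$. Therefore $\sum_ix_iv_i\in\bx\fm G_{n-1}$, and so $v_i\in\fm G_{n-1}$ for all $i$. Thus the image $B$ of $\Psi$ has $\mu(B)=ab_n+rab_{n-1}$. For every $y\in\fm$,
\[
\mu(B)\le\lambda(B/yB)=\lambda(0:_By)\le b_{n-1}\lambda(0:_{L'}y)=b_{n-1}\big(e+(r-1)a-\lambda(yL')\big).
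\]
Hence $ab_n\le(e-a-\lambda(yL'))b_{n-1}$. If $M$ does not have minimal multiplicity, we can choose $y$ with $yL'\ne0$. This proves the inequality.

If $M$ has minimal multiplicity, then $\fm^2L=0$. In each degree $i$ where $F\otimes_RL$ is exact, its cycles and boundaries then both equal $F_i\otimes_R\fm L$. So exactness in degrees $n$ and $n-1$ gives $F_n\otimes_RL/\fm L\cong F_{n-1}\otimes_R\fm L$, that is, $ab_n=(e-a)b_{n-1}$.
\end{proof}

\begin{proposition}\label{prop:ineq}
Let $M\ne0$ be a CM $R$-module of dimension $r$, let $N$ be an $R$-module, and let $j,t$ be integers.
\begin{enumerate}[\rm(1)]
\item If $\Tor^R_n(M,N)=0$ for $j-r<n\le j+t$, then $\beta^R_n(N)\le\gamma(M)\beta^R_{n-1}(N)$ for $j<n\le j+t$.
\item If $\Ext_R^n(M,N)=0$ for $j-r<n\le j+t$, then $\mu_R^n(N)\le\gamma(M)\mu_R^{n-1}(N)$ for $j<n\le j+t$.
\item If $\Ext_R^n(N,M)=0$ for $j<n\le j+t+r$, then $\beta^R_n(N)\le\gamma'(M)\beta^R_{n-1}(N)$ for $j<n\le j+t$.
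\end{enumerate}
If $M$ has minimal multiplicity, then equality holds in {\rm(1)} and {\rm(2)} for $j+1<n\le j+t$.
\end{proposition}

\begin{proof}
We use \ref{para:reduction}. For (1), apply Lemma~\ref{lem:ratio} to the minimal free resolution $F$ of $N$. For (3), note that $\Ext^n_R(N,L)^\vee\cong\HH_n(F\otimes_RL^\vee)$, and apply the lemma to the finite length module $L^\vee$ in place of $M$. Here $\gamma(L^\vee)\le\gamma'(M)$ because $\mu(L^\vee)=\type(M)$.

For (2), let $I$ be the minimal injective resolution of $N$. Its $\fm$-torsion subcomplex $\Gamma_\fm I$ has $\mu_R^n(N)$ copies of the injective hull of $k$ in degree $n$, and its differential vanishes on socles. As $R$ is complete, $F:=(\Gamma_\fm I)^\vee$ is a minimal complex with $\rank F_n=\mu_R^n(N)$. Moreover,
\[
\Hom_R(L,I)=\Hom_R(L,\Gamma_\fm I)\cong(F\otimes_RL)^\vee.
\]
So Lemma~\ref{lem:ratio} applies again.
\end{proof}

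\begin{theorem}\label{thm:test}
Let $M$ and $N$ be nonzero $R$-modules, where $M$ is CM of dimension $r$, and let $j\ge0$.
\begin{enumerate}[\rm(1)]
\item Let $\gamma(M)<1$ and $\ell:=\ell(\gamma(M),\beta_j^R(N))$. If $\Tor_n^R(M,N)=0$ for $j-r<n\le j+\ell$, then $\pd_R(N)<j+\ell$.
\item Let $\gamma(M)<1$, $j\ge\depth(N)$ and $\ell:=\ell(\gamma(M),\mu^j_R(N))$. If $\Ext^n_R(M,N)=0$ for $j-r<n\le j+\ell$, then $\id_R(N)<\infty$.
\item Let $\gamma'(M)<1$ and $\ell:=\ell(\gamma'(M),\beta_j^R(N))$. If $\Ext^n_R(N,M)=0$ for $j<n\le j+r+\ell$, then $\pd_R(N)<j+\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case, Proposition~\ref{prop:ineq} gives $b_n\le\gamma b_{n-1}$ for $j<n\le j+\ell$, where $b_n$ is the relevant Betti or Bass number of $N$ and $\ell=\ell(\gamma,b_j)$. Thus $b_{j+\ell}\le\gamma^\ell b_j$. Since $\gamma<1$ and the $b_n$ are integers, we also have $b_{j+\ell}\le\max\{0,b_j-\ell\}$. Hence $b_{j+\ell}=0$. This proves (1) and (3), and (2) follows by \ref{para:Roberts}.
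\end{proof}

\begin{remark}\label{rmk:compare}
If $M$ has minimal multiplicity, then $\fm L$ lies in the socle of $L$, so $e(M)\le\mu(M)+\type(M)$. Hence $e(M)>2\mu(M)$ implies $e(M)<2\type(M)$, and $e(M)>2\type(M)$ implies $e(M)<2\mu(M)$. Thus Theorem~\ref{thm:test} recovers \cite[Thms.~A and B]{DGS}. For part (4) of the latter, replace $j$ by $j+\dim(N)$. The canonical module of $k[x,y]/(x,y)^3$ is an example with $e(M)=2\mu(M)$ and $\gamma(M)<1$.
\end{remark}

For modules of minimal multiplicity, the divisibility argument of \cite[Lem.~1.5.(2)]{HSV04} now applies over any local ring and to injective dimension as well.

\begin{proposition}\label{prop:nonintegral}
Let $M\ne0$ have minimal multiplicity and dimension $r$, and suppose that $\mu(M)$ does not divide $e(M)$. Let $N\ne0$, $j\ge0$ and $\ell\ge1$.
\begin{enumerate}[\rm(1)]
\item If $2^\ell>\beta^R_j(N)$ and $\Tor_n^R(M,N)=0$ for $j-r\le n\le j+\ell$, then $\pd_R(N)<\infty$.
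\item If $j\ge\depth(N)$, $2^\ell>\mu_R^j(N)$ and $\Ext^n_R(M,N)=0$ for $j-r\le n\le j+\ell$, then $\id_R(N)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $b_n$ as above, Proposition~\ref{prop:ineq} gives $b_{j+\ell}=\gamma(M)^\ell b_j$. If $v\ge2$ is the reduced denominator of $\gamma(M)$, then $v^\ell$ divides $b_j$. Hence $b_j=0$.
\end{proof}

No integral value $h=e(M)/\mu(M)\ge2$ can be allowed here, as is shown by $M=R=k[x_1,\dots,x_{h-1}]/(x_1,\dots,x_{h-1})^2$ and $N=k$.

\section{Sharpness of the number of vanishings}\label{sec:sharp}

Fix a field $k$. We call a local $k$-algebra \emph{admissible} if it is the localization of a finitely generated $k$-algebra at a maximal ideal with residue field $k$.

We follow Heitmann's strategy \cite{Hei93}: build a resolution with many entries that are independent modulo $\fm^2$, and then choose freely how they act on a small module. In place of the generic ring used there, we take a trivial extension by a high syzygy. This works for resolutions of any length.

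\begin{proposition}\label{prop:realize}
Let $a,b,s\ge1$ and $g\ge s+1$. Let $T$ be an admissible algebra, and let $X\ne0$ be a $T$-module with $\grade_T(X)\ge g$. Set $p_n:=\beta^T_{g-n}(X)$, and assume that
\[
ap_n=bp_{n-1}\ \text{ for }1\le n\le s,\qquad ap_{s+1}\ge bp_s.
\]
Then there exist a local $k$-algebra $R$ and $R$-modules $M$ and $N$ such that $\fm^2M=0$, $\mu(M)=a$, $\lambda(M)=a+b$, $\beta_0^R(N)=2p_0$, $\pd_R(N)=\infty$, and $\Tor_n^R(M,N)=0$ for $1\le n\le s$.
\end{proposition}

\begin{proof}
Let $G$ be the minimal free resolution of $X$, and set $P_n:=\Hom_T(G_{g-n},T)$ for $0\le n\le g$. Since $\Ext^i_T(X,T)=0$ for $i<g$, the complex $P$ is a minimal free resolution of length $g$, with ranks $p_n>0$. Let $(B,\fn)$ be the localization of $T\otimes_kT$ at the ideal generated by the two copies of the maximal ideal of $T$. For $\alpha=1,2$, let $P^\alpha$ and $G^\alpha$ be the base changes of $P$ and $G$ along the $\alpha$th flat map $T\to B$.

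\emph{Step 1: a universal chain map.} Let $(\alpha,\beta)$ be $(1,2)$ or $(2,1)$. By the K\"unneth formula, $E:=P^\alpha\otimes_BG^\beta$ is a minimal free resolution over $B$. Set
\[
J^\alpha:=\Coker(E_{g+2}\to E_{g+1}).
\]
This is a $(g+1)$st syzygy, while $P^1$ and $P^2$ are resolutions of length $g$. Hence
\begin{equation}\label{eq:torind}
\HH_n(P^1\otimes_BJ^\alpha)=0=\HH_n(P^2\otimes_BJ^\alpha)\quad\text{for }n\ge1.
\end{equation}
For $1\le n\le g$, the module $P^\alpha_n\otimes_BG^\beta_{g+1-n}=P_n^\alpha\otimes_B(P^\beta_{n-1})^*$ is a summand of $E_{g+1}$. Its map to $J^\alpha$ is adjoint to a map
\[
\xi_n\colon P_n^\alpha\longrightarrow P_{n-1}^\beta\otimes_BJ^\alpha.
\]
For $2\le n\le g$, the relations coming from the summand $P^\alpha_n\otimes_B(P^\beta_{n-2})^*$ of $E_{g+2}$ say that $\xi_{n-1}\partial+(-1)^n\partial\xi_n=0$. After changing the signs of some $\xi_n$, we have $\xi\partial+\partial\xi=0$. By minimality, $J^\alpha/\fn J^\alpha=E_{g+1}\otimes_Bk$. So the entries of the matrices of $\xi_1,\dots,\xi_g$ together form part of a basis of $J^\alpha/\fn J^\alpha$.

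\emph{Step 2: the resolution.} Set $J:=J^1\oplus J^2$, and let $S:=B\ltimes J$ be the trivial extension. Equip $F:=(P^1\oplus P^2)\otimes_BS$ with the $S$-linear differential $\partial+\xi$, where $\xi$ collects the maps of Step~1 for both choices of $(\alpha,\beta)$. Its square is zero because $J^2=0$ as an ideal of $S$. The minimal complex $F$ has the subcomplex $(P^1\oplus P^2)\otimes_BJ$, with quotient $P^1\oplus P^2$. So $\HH_n(F)=0$ for $n\ge1$ by \eqref{eq:torind}.

\emph{Step 3: the module $M$.} Any $k$-linear map $J/\fn J\to\Hom_k(k^a,k^b)$ makes $M:=k^a\oplus k^b$ an $S$-module on which $\fn$ acts as zero. The $n$th differential of $F\otimes_SM$ then vanishes on $F_n\otimes k^b$. On $F_n\otimes k^a$, it is the direct sum of two maps
\[
\varphi^1_n,\varphi_n^2\colon(k^a)^{p_n}\longrightarrow(k^b)^{p_{n-1}}.
\]
By the last sentence of Step~1, all these linear maps can be prescribed arbitrarily. Choose them bijective for $1\le n\le s$ and surjective for $n=s+1$. Then
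\[
\HH_n(F\otimes_SM)\cong\bigoplus_{\alpha}\big(\Ker\varphi_n^\alpha\oplus\Coker\varphi^\alpha_{n+1}\big)=0\quad\text{for }1\le n\le s.
\]
The surjectivity of $\varphi^1_1$ shows that $JM=k^b$, so $\mu(M)=a$.

\emph{Step 4: infinite projective dimension.} Set $R:=S\ltimes M$ and $N:=\HH_0(F\otimes_SR)$, and regard $M$ as an $R$-module through $R\to S$. As a complex of $S$-modules, $F\otimes_SR$ is $F\oplus(F\otimes_SM)$, so it is exact in degrees $1,\dots,s$. Its part in degrees at most $s+1$ therefore extends to a free resolution of $N$. Hence $\Tor^R_n(M,N)=\HH_n(F\otimes_SM)=0$ for $1\le n\le s$. By minimality, $\beta_0^R(N)=2p_0$ and $\beta_1^R(N)=2p_1\ne0$. Finally, the socle of $M$ lies in that of $R$, so $\depth(R)=0$. As $N$ is not free, $\pd_R(N)=\infty$.
\end{proof}

It remains to find modules of large grade whose Betti numbers form a geometric progression in a long range. We use the following building blocks. Let $Q$ be a localized polynomial ring in sufficiently many variables $x_i$. For non-negative integers $n_h$, almost all zero,
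\begin{equation}\label{eq:blocks}
Y:=\bigoplus_h\big(Q/(x_1,\dots,x_h)\big)^{n_h}\quad\text{satisfies}\quad P_Y^Q(t)=\sum_hn_h(1+t)^h.
\end{equation}

\begin{lemma}\label{lem:exact}
Fix $g\ge2$. For an integer $a$, set $i:=\lfloor\log_2a\rfloor$ and $c:=i^2$. If $a$ is sufficiently large, then there are an admissible algebra $T$ and a $T$-module $X$ of grade at least $g$ such that $\beta^T_0(X)=1$ and $\beta^T_u(X)=ca^{u-1}$ for $1\le u\le g$.
\end{lemma}

\begin{proof}
Set
\[
\Theta(t):=\frac{c(1+t)^g}{1-(a-c)t}-\frac{(1+t)^g-1}{t}\in\mathbb Z[[t]].
\]
We claim that, for large $a$, the series $\Theta$ is congruent modulo $t^g$ to a non-negative integer combination of powers of $1+t$.

Granting this, choose $Y$ as in \eqref{eq:blocks} with $P_Y^Q\equiv\Theta\pmod{t^g}$. The Poincar\'e series of $Q$ over $Q\ltimes Y$ is $1/(1-tP_Y^Q(t))$; see \cite{Gul72}. Let $T$ be the localization of $(Q\ltimes Y)[y_1,\dots,y_g]$ at the ideal generated by the maximal ideal of $Q\ltimes Y$ and the variables. Set $X:=T/(Y,y_1,\dots,y_g)$. Then $X$ has grade at least $g$, and
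\[
P^T_X(t)=\frac{(1+t)^g}{1-tP^Q_Y(t)}\equiv\frac{1-(a-c)t}{1-at}=1+\frac{ct}{1-at}\pmod{t^{g+1}},
\]
as required.

We now prove the claim. All congruences are modulo $t^g$, and $0\le u<g$. First, let $E\in\mathbb Z[t]$ have its coefficient of $t^u$ bounded in absolute value by $K_0a^u$ for every $u$. We show that
\begin{equation}\label{eq:digits}
E\equiv\sum_{w=0}^{g-1}\sum_{l=0}^i\delta_{wl}(1+t)^{w2^l}\quad\text{with integers }|\delta_{wl}|\le K,
\end{equation}
where $K$ is an integer depending only on $g$ and $K_0$. Suppose that $t^u$ divides $E$. Since $a<2^{i+1}$, the coefficient of $t^u$ can be written as $\sum_{l=0}^id_l2^{lu}$ with bounded integers $d_l$. Indeed, use the expansion in base $2^u$ if $u\ge1$, and a single term if $u=0$. Subtracting $\sum_ld_l((1+t)^{2^l}-1)^u$ from $E$ removes this coefficient. For $v>u$, it changes the coefficient of $t^v$ by $O(\sum_l2^{lv})=O(a^v)$. Doing this for $u=0,\dots,g-1$ and expanding the powers proves \eqref{eq:digits}.

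By Gauss-Laguerre quadrature, there are distinct positive reals $z_1,\dots,z_g$ and positive reals $\omega_1,\dots,\omega_g$ with $\sum_j\omega_jz_j^u=u!$ for all $u<g$. Set $h_j:=\lfloor z_ja\rfloor$ and $K_0:=\max_u\sum_jz_j^u$. Take $K$ as in \eqref{eq:digits}, and put
\[
\Theta':=\Theta-K\sum_{w=0}^{g-1}\sum_{l=0}^i(1+t)^{w2^l}.
\]
As $a\to\infty$, the coefficient of $t^u$ in $\Theta'$ is $ca^u(1+o(1))$, because the subtracted term contributes only $O(ia^u)$. The matrix $\big(a^{-u}\binom{h_j}{u}\big)$ tends to the invertible matrix $(z_j^u/u!)$. Hence $\Theta'\equiv\sum_jc_j(1+t)^{h_j}$ with real numbers $c_j=c(\omega_j+o(1))$, which are positive for large $a$. The coefficient of $t^u$ in $E:=\Theta'-\sum_j\lfloor c_j\rfloor(1+t)^{h_j}$ is an integer between $0$ and $K_0a^u$. So \eqref{eq:digits} gives
\[
\Theta\equiv\sum_j\lfloor c_j\rfloor(1+t)^{h_j}+\sum_{w,l}(K+\delta_{wl})(1+t)^{w2^l},
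\]
which proves the claim.
\end{proof}

The next lemma keeps the ratio of the progression fixed.

\begin{lemma}\label{lem:fixed}
Let $a,b\ge1$ be integers. There is a constant $\Gamma_0$ with the following property. For every $m\ge1$, there are integers $v\ge1$ and $1\le\Delta\le\Gamma_0^m$, and non-negative integers $n_h$ for $h\ge v+m$, almost all zero, such that
\[
\sum_hn_h\binom hu=\Delta\,(a/b)^{u-v}\quad\text{for }v\le u\le v+m.
\]
\end{lemma}

\begin{proof}
Set $q:=a/(a+b)$, $v:=\kappa m$ and $g:=v+m$, where the integer $\kappa\ge1$ is chosen below. The numbers $\pi_h:=\binom hvq^{h-v}(1-q)^{v+1}$, for $h\ge0$, sum to $1$. More generally,
\begin{equation}\label{eq:moments}
\sum_{h\ge0}\binom huq^{h-v}(1-q)^{v+1}=(a/b)^{u-v}.
\end{equation}
We replace $\pi$ by non-negative weights supported on a finite interval starting at $g$, without changing the moments of order at most $m$.

Choose $\eta>0$ with $q(1+\eta)<1$. Since $\binom hv\le\eta^{-v}(1+\eta)^h$, there are $\sigma<1$ and an integer $\rho\ge2$, depending only on $q$, such that $\pi_h\le\sigma^h$ for all $h\ge H:=\rho v$. Note that $g\le H$. Choose $y\in[g,H]$ at which $\pi$ is largest on this interval. Let $L_0,\dots,L_m$ be the Lagrange interpolation polynomials for the nodes $y,\dots,y+m$.

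For $0<\varepsilon\le1$ and $x\ge0$, one has $x^m/m!\le\varepsilon^{-m}\exp(\varepsilon x)$. Therefore, for $h\ge0$,
\[
|L_i(h)|\le\frac{(h+2H)^m}{i!\,(m-i)!}\le w_h:=(2/\varepsilon)^m\exp(\varepsilon(h+2H)).
\]
For $v\le h<g$, we similarly get $\pi_h\le\binom gm(1-q)^v\le\varepsilon^{-m}\exp(\varepsilon H)(1-q)^v$. Hence
\[
W:=\sum_{h\notin[g,H]}\pi_hw_h\le(2/\varepsilon^2)^m\Big(m\exp(4\varepsilon H)(1-q)^v+\sum_{h>H}\big(\sigma\exp(3\varepsilon)\big)^h\Big).
\]
Fix $\varepsilon$ with $(1-q)\exp(4\varepsilon\rho)<1$ and $\sigma\exp(3\varepsilon)<1$. Then $W\le A^m\tau^v$ for constants $A$ and $\tau<1$ depending only on $q$. We can therefore fix $\kappa$, independent of $m$, such that $W\le q^m/(2H)$.

Since $w_h\ge1$, the interval $[g,H]$ has $\pi$-mass at least $1/2$. So $\pi_y\ge1/(2H)$. As $\pi_{h+1}\ge q\pi_h$, we get $\pi_{y+i}\ge W$ for $0\le i\le m$. Let $\nu$ be obtained by restricting $\pi$ to $[g,H+m]$ and then adding
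\[
\delta_i:=\sum_{h\notin[g,H+m]}\pi_hL_i(h)
\]
at the point $y+i$, for each $i$. Then $\nu\ge0$, because $|\delta_i|\le W$. By Lagrange interpolation, $\sum_h\nu_hf(h)=\sum_h\pi_hf(h)$ for every polynomial $f$ of degree at most $m$.

It remains to clear denominators. Each $L_i$ is integer-valued. So $\binom hvL_i(h)$ is an integer combination of the polynomials $\binom hu$ with $v\le u\le g$, and \eqref{eq:moments} gives $\sum_h\pi_hL_i(h)\in b^{-m}\mathbb Z$. Also $(a+b)^{h+1}\pi_h\in\mathbb Z$, and $\binom hv$ divides $\lcm(1,\dots,h)\le4^h$. Thus, with
\[
\Delta:=b^m(a+b)^{H+m+1}\lcm(1,\dots,H+m),
\]
the numbers $n_h:=\Delta\nu_h/\binom hv$ are non-negative integers. Since $H=\rho\kappa m$, we have $\Delta\le\Gamma_0^m$ for a constant $\Gamma_0$. For $v\le u\le g$, the quotient $\binom hu/\binom hv$ is a polynomial in $h$ of degree at most $m$. The required equalities now follow from \eqref{eq:moments}.
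\end{proof}

\begin{theorem}\label{thm:sharp}
Let $a,b,s\ge1$. There exist a local $k$-algebra $R$ and $R$-modules $M$ and $N$ with $\fm^2M=0$, $\mu(M)=a$, $\lambda(M)=a+b$ and $\pd_R(N)=\infty$, such that
\[
\Tor_n^R(M,N)=0=\Ext_R^n(N,M^\vee)\quad\text{for }1\le n\le s.
\]
Either of the following can be arranged.
\begin{enumerate}[\rm(1)]
\item $a^s\le\beta_0^R(N)<a^{s+1}$, provided that $b=1$ and $a$ is large compared with $s$. In this case $\gamma(M)=\gamma'(M^\vee)=1/a$ and $\ell(1/a,\beta_0^R(N))=s+1$.
\item $\beta_0^R(N)\le\Gamma^s$, where $\Gamma$ depends only on $a$ and $b$.
\end{enumerate}
\end{theorem}

\begin{proof}
The vanishing of Ext follows from that of Tor by Matlis duality.

(1) Take $X$ from Lemma~\ref{lem:exact} with $g=s+1$, and let $a$ be so large that $2c<a$. Then $p_n=ca^{s-n}$ for $0\le n\le s$, and $p_{s+1}=1$. So Proposition~\ref{prop:realize} applies, and $\beta_0^R(N)=2ca^s$.

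(2) Take the integers $n_h$ from Lemma~\ref{lem:fixed} with $m=s+1$, and set $g:=v+m$. Let $X$ be the $Q$-module in \eqref{eq:blocks}. It has grade at least $g$, and $p_n=\Delta(a/b)^{m-n}$ for $0\le n\le m$. So Proposition~\ref{prop:realize} applies, and $\beta_0^R(N)\le2(a\Gamma_0)^{s+1}$.
\end{proof}

The rings in Theorem~\ref{thm:sharp} vary with $s$, and we do not claim sharpness for the test of injective dimension. The following question is left open.

\begin{question}
For a fixed ring $R$ and a fixed CM module $M$ with $\gamma(M)<1$, can the number of vanishings in Theorem~\ref{thm:test} be bounded independently of $N$?
\end{question}

\section{Unboundedness of Bass numbers}\label{sec:Bass}

In this section, $K$ is the Koszul complex on a minimal generating set of $\fm$. For a complex $F$, we write $F_{<n}$ for the subcomplex in degrees less than $n$, and $F_{\ge n}:=F/F_{<n}$.

The first lemma is due to Kimura \cite[Thm.~2.2]{Kim26}. We include a different short proof.

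\begin{lemma}\label{lem:Kimura}
For $C\in\Db(R)$, there is a constant $c$ such that $\beta^R_{n+1}(C)\le c\,\beta^R_n(C)$ for all $n\gg0$.
\end{lemma}

\begin{proof}
For $t\gg0$, the subcomplex of $K$ with $\fm^{t-i}K_i$ in degree $i$ is exact; see \cite[4.1.6]{Avr98}. So $K$ is quasi-isomorphic to a quotient $\overline K$ of finite total length $c$.

Let $F$ be the minimal free resolution of $C$, let $n>\sup\HH(C)+\edim(R)$, and set $Z:=\partial(F_n)$. The cokernel of $\Sigma^{n-1}Z\hookrightarrow F_{<n}$ is quasi-isomorphic to $C$, and $\HH_i(K\otimes_RC)=0$ for $i\ge n$. Hence the map
\[
\HH(K\otimes_R\Sigma^{n-1}Z)\longrightarrow\HH(K\otimes_RF_{<n})\cong\HH(\overline K\otimes_RF_{<n})
\]
is injective. It factors through $\HH(\overline K\otimes_R\Sigma^{n-1}Z)$, whose length is at most $c\,\mu(Z)=c\,\beta^R_n(C)$. Finally, $\HH_1(K\otimes_RZ)$ maps onto $\Tor_1^R(k,Z)$, which has dimension $\beta^R_{n+1}(C)$.
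\end{proof}

The next lemma is the semicontinuity statement mentioned in the introduction. To treat all local rings at once, we pass to DG (differential graded) modules over a DG algebra over $k$. Varieties of such modules were used in a similar way by Nasseh and Sather-Wagstaff \cite{NS17}. For background on DG algebras, see \cite[\S\S1--2]{Avr98}.

\begin{lemma}\label{lem:semicont}
Let $R$ be complete, let $\mathcal S$ be an infinite set of positive integers, and let $X_n\in\Db(R)$ for $n\in\mathcal S$. Suppose there are integers $w$ and $h$ such that every $\HH(K\otimes_RX_n)$ is concentrated in degrees $0,\dots,w$ and has total length at most $h$. Then there exists $m\in\mathcal S$ such that, for each $j$,
\[
\beta^R_j(X_n)\le\beta_j^R(X_m)\quad\text{for infinitely many }n\in\mathcal S.
\]
\end{lemma}

\begin{proof}
Write $R=Q/I$, where $Q$ is regular local and $\edim(Q)=\edim(R)$. Choose a DG $Q$-algebra resolution $U\to R$ such that $U_0=Q$ and each $U_i$ is a finite free $Q$-module \cite[2.1.10]{Avr98}. Then $A:=U\otimes_Qk$ is a non-negatively graded DG $k$-algebra with $A_0=k$ and $\dim_kA_i<\infty$.

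Let $P_n\to X_n$ be a bounded below semifree resolution over $U$. Then $Y_n:=P_n\otimes_Qk$ is a semifree DG $A$-module, and
\[
\HH(Y_n)=\Tor^Q(X_n,k)\cong\HH(K\otimes_RX_n).
\]
Moreover, $k\otimes_AY_n=k\otimes_R(R\otimes_UP_n)$, and $R\otimes_UP_n$ is a free resolution of $X_n$ over $R$. Hence
\[
\beta_j^R(X_n)=\dim_k\Tor_j^A(k,Y_n).
\]

We replace $Y_n$ by a DG module of bounded dimension. Construct a semifree resolution $P'\to Y_n$ over $A$ by adjoining generators in degrees $0,1,2,\dots$. In degree $i$, at most $h+\dim_kP'_{i-1}$ generators are needed to make $\HH_i(P')\to\HH_i(Y_n)$ surjective and $\HH_{i-1}(P')\to\HH_{i-1}(Y_n)$ injective. So $\dim_kP'_i$ is bounded in terms of $A$, $h$ and $i$. The quotient $W_n:=P'/(P'_{>w}+\partial P'_{w+1})$ is a DG $A$-module quasi-isomorphic to $Y_n$. It lives in degrees $0,\dots,w$, and its dimension is bounded independently of $n$.

After shrinking $\mathcal S$, we may assume that all $W_n$ have the same underlying graded vector space $W$. The differential of $W_n$ and the actions of $A_1,\dots,A_w$ on it then define a point $z_n$ of a fixed finite-dimensional affine space over $k$.

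Let $G\to k$ be a semifree resolution over $A$ whose generators span a degreewise finite graded vector space $V$ in non-negative degrees. The complex $G\otimes_AW_n$ computes $\Tor^A(k,Y_n)$. Its underlying graded space $V\otimes_kW$ is degreewise finite and independent of $n$. Its differentials are the values at $z_n$ of fixed matrices $d_j(z)$ of polynomials. Thus $\beta_j^R(X_n)=f_j(z_n)$, where
\[
f_j(z):=\dim_k(V\otimes_kW)_j-\rank d_j(z)-\rank d_{j+1}(z).
\]
Every set $\{z:f_j(z)\ge c\}$ is Zariski closed.

The Zariski closures $Z_i$ of the sets $\{z_n:n\in\mathcal S,\ n\ge i\}$ form a descending chain, which stabilizes. So there is $m\in\mathcal S$ with $z_m\in Z_i$ for all $i$. Suppose that, for some $j$, we had $f_j(z_n)\ge f_j(z_m)+1$ for all large $n\in\mathcal S$. The same inequality would then hold on some $Z_i$, and hence at $z_m$, which is absurd.
\end{proof}

The computation \eqref{eq:syz} below is a variant of Lescot's formula for the Bass series of syzygies \cite{Les86}; see also \cite[\S6]{IMT25}.

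\begin{theorem}\label{thm:Betti}
Let $C\in\Db(R)$ be semidualizing. If $C$ is not a shift of $R$, then $\lim_{n\to\infty}\beta_n^R(C)=\infty$.
\end{theorem}

\begin{proof}
Let $F$ be the minimal free resolution of $C$, and set $b_n:=\rank F_n$. If $F$ is bounded, then $\RHom_R(C,C)\simeq R$ gives $(\sum_nb_n)^2=1$, so $C$ is a shift of $R$. Hence $F$ is unbounded. We may assume that $R$ is complete, and that $C$ and $F$ vanish in negative degrees. We may also assume that $C_i=0$ for $i>a$, for some $a\ge0$. Then $b_n\ge1$ for all $n>a$.

Suppose that $b_n$ does not tend to infinity. Then it is bounded on an infinite set $\mathcal S$ of positive integers. By Lemma~\ref{lem:Kimura},
\begin{equation}\label{eq:window}
\sup_{n\in\mathcal S}b_{n+i}<\infty\quad\text{for each }i\ge0.
\end{equation}
Set $X_n:=\Sigma^n\Hom_R(F_{\ge n},C)$. There is an exact sequence of complexes
\begin{equation}\label{eq:ses}
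0\longrightarrow\Sigma^{-n}X_n\longrightarrow\Hom_R(F,C)\longrightarrow\Hom_R(F_{<n},C)\longrightarrow0,
\end{equation}
whose middle term is quasi-isomorphic to $R$. In particular, $X_n\in\Db(R)$.

\emph{Step 1: the Betti numbers of $X_n$.} The last term of \eqref{eq:ses} has the minimal free resolution $\Hom_R(F_{<n},F)$, whose rank in degree $i$ is $\sum_{p<n}b_pb_{i+p}$. Also $\Tor^R(k,R)$ is one-dimensional. So the long exact sequence of $\Tor^R(k,-)$ gives, for all $j$,
\begin{equation}\label{eq:syz}
\Big|\,\beta_j^R(X_n)-\sum_{l=0}^{n-1}b_{n-1-l}\,b_{j-l}\,\Big|\le1.
\end{equation}

\emph{Step 2: the Koszul homology of $X_n$.} The complex $W:=K\otimes_RC$ lives in degrees $0,\dots,w$, where $w:=a+\edim(R)$, and its homology has finite length. The complex $K\otimes_RX_n\cong\Sigma^n\Hom_R(F_{\ge n},W)$ vanishes in degrees above $w$. Further, $\Hom_R(F_{<n},W)$ vanishes in degrees below $1-n$, and $K$ vanishes in negative degrees. Tensoring \eqref{eq:ses} with $K$ therefore shows that $\HH_i(K\otimes_RX_n)=0$ for $i<0$. For $0\le i\le w$, filtering $F_{\ge n}$ by degree gives
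\[
\lambda\big(\HH_i(K\otimes_RX_n)\big)\le\sum_{p=0}^wb_{n+p}\,\lambda\big(\HH_{i+p}(W)\big).
\]
By \eqref{eq:window}, this is bounded for $n\in\mathcal S$.

\emph{Step 3: comparison.} Let $m$ be given by Lemma~\ref{lem:semicont}, and set $c:=\max\{b_0,\dots,b_{m-1}\}$. For each $j\ge0$, choose $n\in\mathcal S$ with $n>j+a+1$ and $\beta_j^R(X_n)\le\beta^R_j(X_m)$. Then $b_{n-1-l}\ge1$ for $0\le l\le j$. So \eqref{eq:syz}, applied to both $n$ and $m$, yields
\[
b_0+\dots+b_j-1\le\beta_j^R(X_n)\le\beta_j^R(X_m)\le1+c\,(b_{j-m+1}+\dots+b_j).
\]
Let $j$ tend to infinity subject to $j-m+1\in\mathcal S$. The left side tends to infinity, while the right side stays bounded by \eqref{eq:window}. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:Bass}
Let $C\in\Db(R)$ be semidualizing but not dualizing. Then $\mu^n_R(C)\to\infty$, and $\mu^n_R(N)\to\infty$ for every nonzero module $N$ of finite $\mathrm G_C$-dimension. In particular, if $R$ is not Gorenstein, then $\mu_R^n(R)\to\infty$.
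\end{corollary}

\begin{proof}
We may assume that $R$ is complete, so that it has a normalized dualizing complex $D$. By duality, $C':=\RHom_R(C,D)$ is semidualizing and $\beta_n^R(C')=\mu^n_R(C)$ for all $n$. Since $\id_R(C)=\infty$, the complex $C'$ is not a shift of $R$. So $\mu^n_R(C)\to\infty$ by Theorem~\ref{thm:Betti}.

From $N\simeq\RHom_R(N^\dagger,C)$, we get $\RHom_R(k,N)\simeq\RHom_R(k\otimes^{\mathrm L}_RN^\dagger,C)$. Hence $\mu_R^n(N)=\sum_i\beta_i^R(N^\dagger)\mu_R^{n-i}(C)$. As $N^\dagger\not\simeq0$, this tends to infinity too.
\end{proof}

\section{Gorenstein rings and the Auslander-Reiten conjecture}\label{sec:Gor}

We can now treat every CM module with $e(M)\le2\mu(M)$. Taking $C=R$ in the next theorem gives Theorem~\ref{thm-C}. Taking $N=C$ extends \cite[Cor.~5.7]{DGS}, where $M$ has minimal multiplicity and $e(M)<2\mu(M)$.

\begin{theorem}\label{thm:Gor}
Let $C$ be a semidualizing $R$-module, let $N\ne0$ have finite $\mathrm G_C$-dimension, and let $j\ge0$. There is an integer $t\ge1$ such that the following hold for every nonzero CM module $M$ with $e(M)\le2\mu(M)$.
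\begin{enumerate}[\rm(1)]
\item If $\Ext^n_R(M,N)=0$ for $j-\dim(M)<n\le j+t$, then $C$ is dualizing.
\item If $\Tor_n^R(M,C)=0$ for $j-\dim(M)<n\le j+t$, then $C\cong R$.
\end{enumerate}
In particular, $R$ is Gorenstein if and only if it admits a nonzero CM module $M$ with $e(M)\le2\mu(M)$ and $\Ext_R^{\gg0}(M,R)=0$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:Bass} and Theorem~\ref{thm:Betti}, we can choose $t$ such that $\mu_R^{j+t}(N)>\mu_R^j(N)$ if $C$ is not dualizing, and $\beta^R_{j+t}(C)>\beta^R_j(C)$ if $C\not\cong R$. Since $\gamma(M)\le1$, Proposition~\ref{prop:ineq} gives $\mu_R^{j+t}(N)\le\mu_R^j(N)$ in case (1), and $\beta^R_{j+t}(C)\le\beta^R_j(C)$ in case (2). This proves both assertions. For the last one, take $N=C=R$ and $j$ large; conversely, $M=k$ works over a Gorenstein ring.
\end{proof}

Unlike the number $\ell$ in Theorem~\ref{thm:test}, the number $t$ is not explicit.

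Finally, the Generalized Auslander-Reiten Conjecture was verified in \cite[Thm.~6.1]{DGS} for modules of minimal multiplicity and for CM modules with $e(M)<2\mu(M)$. The strict inequality can now be relaxed.

\begin{corollary}
Let $M$ be a nonzero CM $R$-module with $e(M)\le2\mu(M)$. If $\Ext_R^{\gg0}(M,M\oplus R)=0$, then $R$ is Gorenstein and $\pd_R(M)<\infty$.
\end{corollary}

\begin{proof}
The ring is Gorenstein by Theorem~\ref{thm:Gor}. If $M$ has minimal multiplicity, apply \cite[Thm.~D]{DGS}. Otherwise $\gamma(M)<1$, so $\id_R(M)<\infty$ by Theorem~\ref{thm:test}.(2). As $R$ is Gorenstein, $\pd_R(M)<\infty$.
\end{proof}

\end{document}
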